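\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\OC}{\mathcal{OC}}
\newcommand{\AI}{A_\infty}
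\newcommand{\ks}{\mathfrak{ks}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\OL}[1]{\overline{#1}}

\begin{document}
\title[Fano mirrors for orbifold Jacobian algebras]{Kodaira-Spencer map, Fano hypersurfaces\\ and realization of Landau-Ginzburg orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Landau-Ginzburg orbifold $(W,G)$, with $G\subset SL_n(\C)$ finite abelian and $W$ an invariant isolated singularity, is mirror to a direct summand of a smooth Fano variety with a $B$-field. The equivariant matrix factorizations of $W$ form a summand of the monotone Fukaya category, and a Kodaira-Spencer map identifies the corresponding factor of small quantum cohomology with the orbifold Jacobian algebra. The Fano variety depends only on $G$ and a bound for the Milnor number. For example, as its $B$-field varies, one Fano variety produces the $\Z/2$-graded derived category of every smooth complex quintic threefold.

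For the proof, we show that lifts of Sheridan's immersed sphere are weakly unobstructed in a large class of Fano hypersurfaces in toric manifolds, and we compute their potential.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a closed symplectic manifold and let $\bL$ be a finite union of Lagrangians in $X$. A family of weak bounding cochains on $\bL$ has a potential function $W$ \cite{FOOO}, and the localized mirror functor of Cho, Hong and Lau \cite{CHL} sends Lagrangians to matrix factorizations of $W$. When $\bL$ arises from a finite abelian covering, the dual group $G$ acts on the family, and the mirror is a Landau-Ginzburg orbifold $(W,G)$. Mirror symmetry then makes two predictions. The category $MF_G(W)$ of equivariant matrix factorizations should be a part of the Fukaya category of $X$, and the orbifold Jacobian algebra $\Jac(W,G)$ of \cite{BTW,Shk} should be a part of quantum cohomology.

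We first recall what is known about the second prediction. For trivial $G$, a Kodaira-Spencer isomorphism $QH^*(X)\to\Jac(W)$ was constructed for toric manifolds by Fukaya, Oh, Ohta and Ono \cite{FOOO_MS}, and for orbifold spheres by Amorim, Cho, Hong and Lau \cite{ACHL}. Smith \cite{Sm} proved that each isolated critical point of the potential of a monotone torus gives a factor of $QH^*(X)$ and a summand of the Fukaya category. Cho and Lee \cite{CL} introduced the equivariant Kodaira-Spencer map and showed that it is an isomorphism for $T^2$, where $W$ is a cubic and $G=\Z/3$. Punctured surfaces are treated in \cite{HJL}.

On the open string side, orbifold mirrors appear in Seidel's work on the genus two curve \cite{S2} and in Sheridan's work on Fano hypersurfaces in projective space \cite{Sh3}, where $W$ is a Dwork polynomial. The Calabi-Yau hypersurfaces which occur as mirrors in \cite{Sh2,SS,GHHPS} are defined over a Novikov field and are maximally degenerate.

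In each of these results $X$ is given, and $(W,G)$ is of a special form. In contrast, $MF_G(W)$ and $\Jac(W,G)$ make sense for every invariant isolated singularity. It is natural to ask which of them come from symplectic geometry. We show that, for abelian $G\subset SL_n(\C)$, all of them do.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:1}
Let $G\subset SL_n(\C)$ be a finite abelian group and let $\mu\geq1$. There is a smooth Fano variety $X$ with the following property. For every $G$-invariant $W\in\C[[x_1,\dots,x_n]]$ with $W(0)=0$ and an isolated critical point of Milnor number at most $\mu$, there are a $B$-field $B\in H^2(X;\C^*)$ and an idempotent $e\in QH^*(X,B)$ such that
\begin{enumerate}[(1)]
\item the summand $D^\pi\CF(X,B)_e$ of the monotone Fukaya category is quasi-equivalent to $MF_G(W)$;
\item the closed-open map induces an isomorphism of $\Z/2$-graded algebras
\[\ks: e\cdot QH^*(X,B)\longrightarrow \Jac(W,G).\]
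\end{enumerate}
\end{theorem}

All coefficients are complex numbers, and $QH^*$ is small quantum cohomology. The Fukaya category includes a bounding cochain, as explained in Section \ref{sec:fuk}. No genericity or weighted homogeneity is assumed for $W$. Through Orlov's theorem we obtain the following.

\begin{corollary}[Corollary \ref{cor:cy}]
For each $n\geq3$ there is a smooth Fano variety $X$ such that the $\Z/2$-graded derived category of every smooth hypersurface of degree $n$ in $\C\PP^{n-1}$ is a summand of $D^\pi\CF(X,B)$ for some $B$. The same holds for the K3 categories of all smooth cubic fourfolds.
\end{corollary}

Thus no large complex structure limit is involved, and the complex moduli of the Calabi-Yau variety are carried by $B$. The price is that $X$ has large dimension and that we describe only one summand of it.

The variety $X$ is a hypersurface in a toric manifold $Y$ of dimension $N-1$. A choice of $N$ monomials of its linear system gives a cover of the pair of pants, and a large compact part of this cover embeds in $X$. Let $\bL$ be the union of the lifts of Sheridan's immersed sphere \cite{Sh1}, and let $\Gamma$ be dual to the covering group. For a toric divisor $D_v$, let $a(v)\in\Z^N_{\geq0}$ list the orders of vanishing of the $N$ monomials along $D_v$.

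\begin{theorem}[Theorems \ref{thm:pot} and \ref{thm:ks}]\label{thm:2}
Under Assumption \ref{as}, $\bL$ is weakly unobstructed with potential
\[W_t=c_0z_1\cdots z_N+\sum_v c_vt_vz^{a(v)},\]
where $c_0$ and all $c_v$ are non-zero constants, and the $t_v\in\C^*$ are the parameters of the $B$-field. Every isolated critical point of $W_t$ on $W_t^{-1}(0)$, with stabilizer $G\subset\Gamma$, gives a summand of the Fukaya category and a factor of quantum cohomology as in Theorem \ref{thm:1}.
\end{theorem}

The function $W_t$ is the expected mirror of Givental and Hori-Vafa \cite{Gi,HV}, written on an orbifold chart. For Fermat hypersurfaces it was computed by Sheridan \cite{Sh3}, and that computation is an input to ours. Monomial deformation classes for other toric divisors appear in the Calabi-Yau setting in \cite{SS,GHHPS}.

Let us outline the proofs. A grading determines $W_t$ up to the constants. To see that $c_v\neq0$, we degenerate $X$, push the discs down to projective space, and show that counts of discs with prescribed contact orders are multiplicative. The covering group does not act on $X$, so the semi-direct product description of \cite{CL} is not available. We use instead a graded version of the Floer kernel of \cite{CL}, which can be compared with a Koszul resolution directly. The passage from a smooth subcategory to a summand is the automatic generation argument of Ganatra, Sanda and Smith \cite{Ga,Sa,Sm}.

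To deduce Theorem \ref{thm:1}, we need $W_t$ to contain a long list of prescribed monomials. The obvious toric variety with these rays is far from Fano. We add new Cox coordinates which make the hypersurface Fano and which contribute only non-degenerate directions to the mirror. Repeating Cox coordinates is the simplicial wedge construction \cite{BBCG}. The outcome resembles the theorem of Haase and Melnikov \cite{HM} that every lattice polytope is a face of a reflexive one.

Section \ref{sec:pre} collects the results that we quote. In Section \ref{sec:lag} we construct $\bL$, and in Section \ref{sec:mc} we compute its potential. Section \ref{sec:ker} identifies its Floer algebra at a critical point, and Section \ref{sec:KS} completes the proof of Theorem \ref{thm:2}. In Section \ref{sec:real} we construct $X$ and prove Theorem \ref{thm:1}. Section \ref{sec:cy} treats Calabi-Yau hypersurfaces.

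\begin{notation}
For $I\subset[N]=\{1,\dots,N\}$, let $\one_I\in\Z^N$ be the indicator vector, and put $\one=\one_{[N]}$, $\one_i=\one_{\{i\}}$. For a vector $a$ we write $|a|=\sum a_i$ and $z^a=\prod z_i^{a_i}$. We write $\AI$-operations as $m_s$, with the conventions of \cite{CL}. A superscript such as $m_s^{b_0,\dots,b_s}$ means that $b_0,\dots,b_s$ are inserted any number of times in the $s+1$ gaps, and $m(e^b)=\sum_s m_s(b,\dots,b)$.
\end{notation}

\section{Preliminaries}\label{sec:pre}
\subsection{Matrix factorizations and orbifold Jacobian algebras}
Let a finite abelian group $G$ act diagonally on $\C^n$. Let $W\in\C[[x_1,\dots,x_n]]$ be invariant, with $W(0)=0$ and an isolated critical point. We write $MF_G(W)$ for the split closure of the $\Z/2$-graded dg category of equivariant matrix factorizations, and $\C^{st}$ for the Koszul factorization associated with the sequence $(x_1,\dots,x_n)$. The orbifold Jacobian algebra is
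\[\Jac(W,G)=\Big(\bigoplus_{g\in G}\Jac(W|_{\mathrm{Fix}(g)})\,\xi_g\Big)^G,\]
with the product of \cite{Shk}; see also \cite[Section 3]{CL}. Jacobian algebras are always taken at the origin.

\begin{theorem}\label{thm:mf}
\begin{enumerate}[(a)]
\item \cite{Dyc,PV} $MF_G(W)$ is smooth and proper, and is split-generated by $\C^{st}\otimes\C[G]$.
\item \cite{Shk} There is an algebra isomorphism $HH^*(MF_G(W))\cong\Jac(W,G)$.
\item \cite{Kn} Adding to $W$ a non-degenerate quadratic form in an even number of new $G$-invariant variables does not change $MF_G(W)$.
\end{enumerate}
\end{theorem}

We also use finite determinacy. If $W$ has Milnor number at most $\mu$, and $W'$ is invariant with $W'-W\in\fm^{\mu+2}$, then $W'$ and $W$ differ by an equivariant formal change of coordinates. This follows from the usual homotopy method by averaging the vector fields over $G$.

\subsection{Monotone Fukaya categories}\label{sec:fuk}
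Let $(X,\omega)$ be closed and simply connected with $[\omega]=c_1(X)$, and let $B:H_2(X;\Z)\to\C^*$ be a homomorphism. We use the $\Z/2$-graded monotone Fukaya category of \cite[Section 2]{Sh3}, with curves weighted by $B$ as in \cite[Section 1.1]{Sm}. Its objects are oriented spin monotone Lagrangians $L$ with an extension of $B$ to $H_2(X,L;\Z)$. We only need the part where the count of Maslov index two discs is zero.

For a full subcategory $\CA$ there are maps $\CO:QH^*(X,B)\to HH^*(\CA)$ and $\OC:HH_*(\CA)\to QH^*(X,B)$ with the following properties; see \cite[Section 2]{Sh3} and \cite[Section 2]{Sm}.
\begin{enumerate}[(F1)]
\item $\CO$ is a unital algebra homomorphism, and $\OC(\CO(\alpha)\cap c)=\alpha\ast\OC(c)$.
\item The pairing $(\phi,c)\mapsto\langle\OC(\phi\cap c),1\rangle$ identifies $HH^*(\CA)$ with the dual of $HH_*(\CA)$.
\item (Cardy relation) Up to sign, $\langle\OC(c),\OC(c')\rangle$ is the Mukai pairing of $c$ and $c'$.
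\item For any object $K'$, the endomorphism $\CO^0(\OC(c))$ of $K'$ factors through a twisted complex over $\CA$.
\end{enumerate}
Each property comes from a chain level identity between multilinear operations, which count rigid curves with arbitrarily many boundary inputs.

Let $\bL$ be a finite sum of objects and let $b\in CF^{odd}(\bL,\bL)$. We call $b$ \emph{finite} if, for each of these operations and each choice of the other inputs, inserting copies of $b$ in all possible ways gives only finitely many non-zero terms. If $b$ is finite and $m(e^b)=0$, then $(\bL,b)$ can be adjoined as an object, and (F1)--(F4) continue to hold. Indeed, evaluate each identity with $b$ inserted in all ways. The terms in which some $m_s$ is applied to copies of $b$ alone add up to zero, and the remaining terms are the identity for the deformed operations. This is the same argument as for twisted complexes. It is the simplest case of the monotone weak bounding cochains of \cite[Sections 4 and 5]{Sh3}, since no strict unit is needed when $m(e^b)=0$.

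We write $\CF(X,B)$ for the enlarged category; only one bounding cochain will be used. An idempotent $e\in QH^*(X,B)$ defines, through $\CO$, a direct summand $D^\pi\CF(X,B)_e$ of its split-closed derived category. The next statement is due to Ganatra, Sanda and Smith \cite{Ga,Sa,Sm}. We recall the proof to show that it uses only (F1)--(F4).

\begin{prop}\label{prop:gen}
Suppose that the endomorphism algebra $\CA_K$ of an object $K$ is homologically smooth. Then there is an idempotent $e$ such that $K$ split-generates $D^\pi\CF(X,B)_e$ and $\CO:e\cdot QH^*(X,B)\to HH^*(\CA_K)$ is an isomorphism.
\end{prop}
\begin{proof}
The algebra $\CA_K$ is smooth and proper, so its Mukai pairing is non-degenerate \cite{Shk0}. By (F3), $\OC$ is injective and the Poincar\'e pairing is non-degenerate on its image $\mathcal I$. By (F1), $\mathcal I$ is an ideal. Hence $QH^*=\mathcal I\oplus\mathcal I^\perp$ is a decomposition into ideals, and $\mathcal I=e\cdot QH^*$ for an idempotent $e$. By (F1) and (F2), $\CO$ is the transpose of $\OC$, so it is surjective with kernel $\mathcal I^\perp$. In particular $e$ acts on $K$ as the identity. Since $e$ lies in the image of $\OC$, (F4) gives generation.
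\end{proof}

\subsection{The immersed sphere in the pair of pants}\label{sec:pants}
Let $N\geq5$. Put $\OL\CP=\{\sum s_i=0\}\subset\C\PP^{N-1}$, let $H_i=\{s_i=0\}$, and let $\CP=\OL\CP\setminus\bigcup H_i$, with the Fubini-Study form $\omega_{FS}$. Then $H_1(\CP)=\Z^N/\Z\one$. A vector $p\in\Q^N$ with $|p|=1$ defines a multivalued volume form $\mathrm{Res}\,(s^p\,d\!\log s/\sum s_i)$ on $\CP$, and hence a $\Q$-grading on Floer complexes.

\begin{theorem}[Sheridan \cite{Sh1,Sh2,Sh3}]\label{thm:sh}
There is an immersed Lagrangian sphere $\OL L$ in $\CP$, with transverse double points, whose exact Floer algebra $\OL\CA$ has the following properties.
\begin{enumerate}[(a)]
\item It has a basis $\theta_I$, $I\subset[N]$. The double points give the generators with $I\neq\emptyset,[N]$. The generator $\theta_I$ has parity $|I|$, weight $\one_I\in H_1(\CP)$ and degree $\sum_{i\in I}(1-2p_i)$.
\item We have $m_1=0$, and $m_2$ makes $\OL\CA$ the exterior algebra on $\theta_1,\dots,\theta_N$, with unit $\theta_\emptyset$.
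\item For $b=\sum z_i\theta_i$ we have $m(e^b)=c_0z_1\cdots z_N\,\theta_\emptyset$ with $c_0\neq0$.
\item Lift $\OL L$ to the Fermat cubic $\{\sum u_i^3=0\}$ by $s_i=u_i^3$. The first order deformation class of the divisor $\{u_i=0\}$, evaluated on $(b,\dots,b)$, is a non-zero multiple of $z_i^3\theta_\emptyset$.
\end{enumerate}
\end{theorem}

\section{Lagrangian spheres in Fano hypersurfaces}\label{sec:lag}
\subsection{Toric setup}
Let $Y$ be a smooth projective toric variety of dimension $N-1$, with torus $\TT$ and toric divisors $D_v$. Let $\CL$ be a nef line bundle such that $-K_Y-\CL$ is ample. Smooth members $X$ of $|\CL|$ are Fano, and their monotone symplectic type does not depend on the member.

The Laurent monomials of class $\CL$ in the Cox coordinates form an affine lattice $M$ of rank $N-1$. Fix affinely independent $\sigma_1,\dots,\sigma_N\in M$ which are regular sections. Let $a(v)_i$ be the order of $\sigma_i$ along $D_v$, and put
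\[\Lambda=\Z\one+\sum_v\Z\,a(v)\subset\Z^N,\qquad \Gamma=\Hom(\Z^N/\Lambda,\C^*)\subset SL_N(\C).\]
Equivalently, $\Lambda$ consists of the vectors $(\varphi(\sigma_i))_i$ for integral affine functions $\varphi$ on $M$. The map $\pi=[\sigma_1:\dots:\sigma_N]$ is a covering of $\TT$ onto the torus of $\C\PP^{N-1}$ with group $\Z^N/\Lambda$. It identifies $H_1(\TT)$ with $\Lambda/\Z\one$, and sends a meridian of $D_v$ to $a(v)\notin\Z\one$.

\begin{assumption}\label{as}
\begin{enumerate}[(i)]
\item The only vectors of $\Lambda$ with entries in $\{0,1\}$ are $0$ and $\one$.
\item There is $p\in\Q^N$ with $|p|=1$, $0<p_i<\frac14$ for all $i$, and $p\cdot a(v)<\frac12$ for all $v$.
\end{enumerate}
\end{assumption}

We fix such a $p$ and put $\kappa_v=1-p\cdot a(v)$. Then
\begin{equation}\label{eq:kappa}
\tfrac12<\kappa_v<1,\qquad \sum_v\kappa_vD_v\sim_\Q-K_Y-\CL .
\end{equation}
By (ii), $N\geq5$ and each $a(v)$ has at least three zero entries. By (i), each $a(v)$ has an entry at least $2$.

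\subsection{The Lagrangian $\bL$}\label{sec:data}
Fix a relatively compact open set $U\subset\CP$ containing $\OL L$. We use Floer and perturbation data which are trivial outside $U$, meaning that there the Hamiltonian terms vanish and the complex structure is the standard one. Up to the arbitrarily small perturbation needed for regularity, we take the Hamiltonian terms to vanish on the thick part of each domain and to be cut-offs of the Floer Hamiltonians on ends and necks. A disc with $s$ punctures has at most $2s$ ends and necks, so its total curvature is bounded by a constant times $s$.

For small $\delta>0$, there is a toric K\"ahler form $\omega$ on $Y$ in the class $\sum\kappa_vD_v$ which equals $\delta\pi^*\omega_{FS}$ near $\pi^{-1}(\OL U)$. To see this, take a potential $\phi$ for this class, viewed as a strictly convex function on $\R^{N-1}$. It grows at least linearly because all $\kappa_v>0$. The Fubini-Study potential $\phi_{FS}$ grows at most linearly. So for a large constant $C$ and small $\delta$, a regularized maximum of $\phi$ and $C+\delta\phi_{FS}$ equals the latter on a given ball and equals $\phi$ outside a compact set. Let $\lambda$ be the resulting primitive of $\omega$ on $\TT$. A surface $u$ with boundary in $\TT$ satisfies
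\begin{equation}\label{eq:area}
\int u^*\omega=\sum_v\kappa_v\,(u\cdot D_v)+\int_{\partial u}\lambda .
\end{equation}

Let $f=\sum\sigma_i$, let $g$ be a general section of $\CL$, and put $X_\varepsilon=\{f+\varepsilon g=0\}$. The fibre $X_0$ is usually singular, but $X_0\cap\TT=\pi^{-1}(\CP)$ is smooth. By Assumption \ref{as}(i) and Theorem \ref{thm:sh}(a), the lifts $L_\chi$ of $\OL L$, $\chi\in\Z^N/\Lambda$, are embedded spheres. For small $\varepsilon\neq0$, symplectic parallel transport carries a neighbourhood of $\pi^{-1}(\OL U)$ into the smooth hypersurface $X=X_\varepsilon$. We keep the name $L_\chi$ for the images and put $\bL=\bigoplus_\chi L_\chi$. These spheres are simply connected, hence monotone.

We lift the data from $\CP$, multiply the Hamiltonians by $\delta$, and transport them to $X_\varepsilon$. We then modify them so that they are regular, and trivial outside the image of $\pi^{-1}(U)$. For each fixed number of inputs, the modification is taken to tend to zero with $\varepsilon$.

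Any curve with a point in this image has $u\cdot D_v\geq0$ for all $v$. By \eqref{eq:kappa}, the equation $\sum\kappa_vk_v=1$ has no solution in non-negative integers. Hence there are no discs of Maslov index two on $L_\chi$, and no spheres of Chern number one through a chord. All other bubbling is excluded by index, as usual in the monotone case. So these data may be used to define $\CF(X,B)$.

Weighting $u$ by $\prod t_v^{u\cdot D_v}$, we get an $\AI$-category $\CA$ over $R=\C[t_v]$ with objects $L_\chi$. It has generators $\theta_I^\chi\in CF(L_\chi,L_{\chi+\one_I})$, and we put $\theta_I=\sum_\chi\theta_I^\chi$ and $1_\bL=\theta_\emptyset$. Specializing to $t_v\in\C^*$ gives a full subcategory of $\CF(X,B)$, where
\[B(\beta)=\prod_vt_v^{\,D_v\cdot\beta}.\]

\subsection{Gradings}
The multivalued form $\mathrm{Res}\,(\sigma^p\,d\!\log x/(f+\varepsilon g))$ on $X\cap\TT$, where $x$ denotes coordinates on $\TT$, has a pole of order $\kappa_v$ along $D_v$. At $\varepsilon=0$ it is a constant multiple of the pull-back of the form in Section \ref{sec:pants}. Hence a polygon $u$ with inputs $\theta_{I_1},\dots,\theta_{I_s}$, output $\theta_{I_0}$ and $k_v=u\cdot D_v$ satisfies
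\begin{align}
\sum_{j\geq1}\one_{I_j}-\one_{I_0}&\equiv\sum_vk_va(v)\pmod{\Z\one},\label{eq:wt}\\
\ind D_u&=\deg\theta_{I_0}-\sum_{j\geq1}\deg\theta_{I_j}+2\sum_v\kappa_vk_v.\label{eq:ind}
\end{align}
Give $t_v$ weight $a(v)$ and degree $2\kappa_v$. Then $m_s$ preserves weight and has degree $2-s$. Give $z_i$ weight $-\one_i$ and degree $2p_i$, so that
\[b=b(z)=\sum_iz_i\theta_i\]
has weight $0$ and degree $1$. All the variables $t_v,z_i$ have positive degree, so homogeneous power series in them are polynomials.

\begin{lemma}\label{lem:deg}
The monomials $t^kz^\alpha\theta_I$ of weight $0$ and degree at most $2$ are:
\[\theta_\emptyset\ \ (\text{degree }0);\qquad z_i\theta_i\ \ (\text{degree }1);\qquad z_iz_j\theta_{\{i,j\}},\ \ z^\one\theta_\emptyset,\ \ t_vz^{a(v)}\theta_\emptyset\ \ (\text{degree }2).\]
\end{lemma}
\begin{proof}
Weight zero means that $\alpha=\sum k_va(v)+\one_I+q\one$ for an integer $q$. The degree is then $d=|I|+2|k|+2q$. On the other hand $\deg\theta_i>\frac12$ and $\deg t_v>1$, so $d>\frac12|I|+|k|$ unless $I$ and $k$ are both trivial. If $I$ and $k$ are trivial, then $q=0$ or $1$. Otherwise $d\in\{1,2\}$ and $|I|\equiv d\pmod 2$, which leaves $(d,|I|,|k|)=(1,1,0)$, $(2,2,0)$ or $(2,0,1)$. In each of these cases $q=0$.
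\end{proof}

\section{MC formalism and the potential function}\label{sec:mc}
By Lemma \ref{lem:deg}, the potential involves only discs which meet the toric boundary at most once. We first count their images in $\OL\CP$.

\subsection{Discs with prescribed contact orders}
Call $a\in\Z^N_{\geq0}$ \emph{admissible} if it has at least three zero entries and some entry at least $2$. An admissible vector is not congruent to any $\one_I$ modulo $\Z\one$.

\begin{definition}
For admissible $a$, let $\beta_a$ be the Hochschild cochain of $\OL\CA$ which counts rigid pairs $(u,\zeta)$. Here $u$ is a polygon in $\OL\CP$ with boundary on $\OL L$ and at least one input, solving the same perturbed equation as for $m_s$, and $\zeta$ is an interior point such that $u^*H_i=a_i\,\zeta$ as divisors for all $i$.
\end{definition}

The condition makes sense because $u$ is holomorphic near $\bigcup H_i$. Every such $u$ meets $U$ in an open set. So we can, and do, choose the data in $U$ so that all the moduli spaces of this subsection are regular, including the conditions on jets; see \cite[Section 6]{CM}. The cochain $\beta_a$ has weight $-a$ and degree $2p\cdot a$.

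\begin{lemma}\label{lem:prod}
$\beta_a$ is a cocycle. If $a$, $a'$ and $a+a'$ are admissible, then
\[\beta_{a+a'}=\pm\beta_a\cup\beta_{a'}+\partial h\]
for a cochain $h$ of weight $-(a+a')$ and degree $2p\cdot(a+a')-1$.
\end{lemma}
\begin{proof}
Consider a Gromov limit of pairs $(u,\zeta)$. Components which are not spheres meet each $H_i$ non-negatively. A non-constant sphere meets every $H_i$ positively, since $H_i$ is a hyperplane in $\OL\CP$. As $a$ has a zero entry, there are no spheres.

Next consider a tree of disc bubbles which carries no input. Its vector of intersection numbers is $a$ or $0$, according to whether it absorbs $\zeta$. It is attached at a single boundary point, so this vector is congruent to some $\one_I$, where $I$ records the corner at the attaching point. Admissibility excludes $a$. So the vector is $0$, there is no corner, and the tree has area zero by exactness. Thus there are no such bubbles. In particular $\zeta$ cannot approach the boundary away from the punctures, and the only degenerations are the usual breakings along chords. This shows that $\beta_a$ is well defined and closed.

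Now view the domain as the upper half plane with the output at infinity. For $r\in[0,\infty)$ put $\zeta'=\zeta+r\,\mathrm{Im}\,\zeta$, and consider triples $(u,\zeta,r)$ with
\[u^*H_i=a_i\,\zeta+a_i'\,\zeta'\quad\text{for all }i.\]
Let $h$ count the rigid ones. For small $r$, the condition says that the intersection numbers are $a+a'$ and that a local holomorphic expression for $s_i\circ u$, as a function of the coordinate $w$, has zero remainder modulo $(w-\zeta)^{a_i}(w-\zeta')^{a_i'}$. The remainder is smooth in $(u,\zeta,r)$ up to $r=0$. So the one-dimensional moduli spaces are manifolds with boundary at $r=0$, and that boundary contributes $\beta_{a+a'}$.

Bubbling is excluded as before, since a bubble tree now has intersection vector $0$, $a$, $a'$ or $a+a'$. Breaking at finite $r$ contributes $\partial h$. As $r\to\infty$, the points $\zeta$ and $\zeta'$ move into two different components, attached in this order to a main component. These curves contribute $\beta_a\cup\beta_{a'}$, exactly as in the proof that $\CO$ is multiplicative.
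\end{proof}

For a Hochschild cochain $\phi$ of $\OL\CA$ put $\ev(\phi)=\sum_s\phi_s(b,\dots,b)$.

\begin{prop}\label{prop:ca}
For admissible $a$ we have $\ev(\beta_a)=c_az^a\theta_\emptyset$ with $c_a\neq0$.
\end{prop}
\begin{proof}
Let $\phi$ have weight $-a$ and degree $2p\cdot a-j$, with $j\in\{0,1\}$. A term $z^\alpha\theta_I$ of $\ev(\phi)$ has $\alpha=a+\one_I+q\one$ and $|I|+2q=-j$. If $q<0$, then $\alpha\geq0$ forces $q=-1$ and forces $I$ to contain the three zero entries of $a$, whereas $|I|=2-j$. So $q\geq0$. Hence $\ev(\phi)$ is a multiple of $z^a\theta_\emptyset$ if $j=0$, and is zero if $j=1$.

In the case $j=1$, it follows that $\ev(\partial\phi)$ consists only of terms in which $m(e^b)$ is an input of $\phi$. These are divisible by $z^\one$, and $z^a$ is not. Therefore $c_a$ depends only on the class of $\beta_a$. Moreover, the coefficient of $z^{a+a'}\theta_\emptyset$ in $\ev(\beta_a\cup\beta_{a'})$ is $\pm c_ac_{a'}$. Lemma \ref{lem:prod} now gives
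\[c_{a+a'}=\pm c_ac_{a'}.\]

The discs counted by $\beta_{3\one_i}$ lift to the discs in the Fermat cubic which meet $\{u_i=0\}$ once and miss the other coordinate hyperplanes. So $c_{3\one_i}\neq0$ by Theorem \ref{thm:sh}(d). Writing $3a$ as a sum in two ways, with all partial sums admissible, we obtain
\[c_a^3=\pm c_{3a}=\pm\prod_ic_{3\one_i}^{a_i}\neq0.\qedhere\]
\end{proof}

\subsection{Degeneration of the hypersurface}
\begin{lemma}\label{lem:degen}
Fix $s_0$. If $\varepsilon$ is small, then for $s\leq s_0$ the operation $m_s$ of $\CA$ agrees, modulo terms of order two in $t$, with the lift of
\[m_s^{\OL\CA}+\sum_v\pm t_v(\beta_{a(v)})_s .\]
\end{lemma}
\begin{proof}
Let $O_v$ be the open orbit of $D_v$ and put $Z_v=X_0\cap(\TT\cup O_v)$. Since $a(v)$ has zero entries, $f|_{O_v}$ is a non-empty sum of affinely independent monomials. So $Z_v$ is smooth and transverse to $O_v$, and $\pi$ extends to a map $Z_v\to\OL\CP$.

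A polygon in $Z_v$ with $u\cdot D_v=1$ projects to one with contact orders $a(v)$ at a single point $\zeta$. Conversely, take a polygon downstairs with these contact orders. The loop around $\zeta$ has class $a(v)\in\Lambda$, so the punctured polygon lifts, uniquely once $\chi$ is chosen at one boundary component. Near $\zeta$ the lift is the product of the cocharacter $v$, evaluated at $w-\zeta$, with a holomorphic map to $\TT$. So it extends over $\zeta$ and meets $O_v$ transversally. Both deformation problems are governed by the logarithmic tangent bundle, so regularity and orientations correspond. Polygons missing all the $D_v$ correspond to polygons in $\CP$ in the same way.

It remains to compare $Z_v$ with $X_\varepsilon$. Let $u_\varepsilon$ be rigid polygons in $X_\varepsilon$, with $\varepsilon\to0$, with fixed asymptotics, and with intersection vector $0$ or the $v$-th basis vector. Their energies are bounded by \eqref{eq:area}. The manifolds $X_\varepsilon$ and the data converge smoothly near $\pi^{-1}(\OL U)$, and elsewhere $u_\varepsilon$ is a holomorphic map to $Y$. So a subsequence has a Gromov limit in $X_0\subset Y$.

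The sum of the numbers $\sum_w\kappa_w(u\cdot D_w)$ over the components $u$ of the limit is at most $\kappa_v<1$. Polygon components contribute non-negatively. A non-constant sphere contributes its area, which is a positive integer. So does a non-constant disc bubble, because $L_\chi$ is simply connected. Hence there are no bubbles. The polygon components then miss $D_w$ for $w\neq v$, so they lie in the smooth manifold $Z_v$. By regularity the limit is a single rigid polygon.

Conversely, near the image of a regular rigid polygon in $Z_v$ the $X_\varepsilon$ form a smooth family. By the implicit function theorem the polygon deforms uniquely, with the same sign. Only finitely many moduli spaces are involved, and the lemma follows.
\end{proof}

From now on $s_0\geq N$, $s_0\geq|a(v)|$ for all $v$, and $\varepsilon$ is as in Lemma \ref{lem:degen}.

\begin{theorem}\label{thm:pot}
Under Assumption \ref{as} we have $m(e^b)=W_t(z)\,1_\bL$ in $\CA\otimes\C[z]$, where
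\[W_t=c_0z_1\cdots z_N+\sum_vc_vt_vz^{a(v)},\qquad c_0\neq0,\quad c_v=\pm c_{a(v)}\neq0.\]
\end{theorem}
\begin{proof}
The element $m(e^b)$ has weight $0$ and degree $2$. For each $\chi$, Lemma \ref{lem:deg} lists its possible terms, and Lemma \ref{lem:degen} computes their coefficients in $\OL\CP$. The coefficient of $z_iz_j\theta_{\{i,j\}}$ vanishes by Theorem \ref{thm:sh}(b). The others are given by Theorem \ref{thm:sh}(c) and Proposition \ref{prop:ca}, and do not depend on $\chi$.
\end{proof}

\section{Floer kernel at a critical point}\label{sec:ker}
Fix $t_v\in\C^*$ and a point $z^0$ with $W_t(z^0)=0$. Put $b^0=b(z^0)$, and let $\CA^{b^0}$ be the endomorphism algebra of $(\bL,b^0)$. The polynomial $W_t$ is $\Gamma$-invariant. Let $G\subset\Gamma$ be the stabilizer of $z^0$, and let $\widehat W$ be the formal germ of $W_t$ at $z^0$.

\begin{prop}\label{prop:end}
If $z^0$ is an isolated critical point of $W_t$, then $D^\pi\CA^{b^0}\simeq MF_G(\widehat W)$.
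\end{prop}

We first make the unit strict.

\begin{lemma}\label{lem:unit}
There is a homogeneous $R$-linear $\AI$-isomorphism $\Phi:\CA\to\CA'$, with $\Phi_1\equiv\mathrm{id}$ modulo $t$, such that the $\theta_\emptyset^\chi$ are strict units of $\CA'$. It takes $b$ to $b$, and $\CA'$ has the same potential $W_t$.
\end{lemma}
\begin{proof}
Modulo $t$, the category $\CA$ is minimal and the $\theta_\emptyset^\chi$ are units for $m_2$. By \cite[Lemma 2.1]{S1}, a formal diffeomorphism with linear term the identity makes them strict units. For a strictly unital category, the normalized Hochschild cochains of positive length form a quasi-isomorphic dg Lie subalgebra of all cochains of positive length. Hence the deformation over $R$ is gauge equivalent, order by order in $t$, to a normalized one. All these steps can be carried out with homogeneous cochains, so the result is polynomial in $t$.

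By Lemma \ref{lem:deg}, $\sum_s\Phi_s(b,\dots,b)=b$ and $\sum\Phi_s(b,\dots,b,1_\bL,b,\dots,b)=1_\bL$. The functor equation then gives $m'(e^b)=W_t\,1_\bL$.
\end{proof}

Inserting $b^0$ in $\Phi$ gives finite sums, by homogeneity, and hence an isomorphism $\CA^{b^0}\cong(\CA')^{b^0}$. So we may assume that $\CA$ is strictly unital.

\begin{proof}[Proof of Proposition \ref{prop:end}]
We keep track of the grading by a variable $T$. Choose an integer $D>0$ with $Dp\in\Z^N$, let $\deg T=2/D$, and substitute
\[t_v(T)=t_vT^{D\kappa_v},\qquad z_i^0(T)=z_i^0T^{Dp_i}.\]
We obtain a graded $\AI$-algebra $\CA_T$ over $\C[T]$ and a potential $W_T\in S=\C[T,z]$ with $W_T(z^0(T))=0$. Until the last step, $b^0$ means $b(z^0(T))$.

\emph{Step 1: the kernel.} Put
\[E=\big(\CA_T\otimes\C[z],\ m_1^{b^0,b(z)}\big).\]
Up to the usual signs, this is a graded matrix factorization of $W_T$. Let $\Gamma$ act on $CF(L_\chi,L_{\chi'})$ by the character $\chi'$, and on $z_i$ by the character $-\one_i$. Right multiplication by $z_i\theta_i$ preserves the total character, so $E$ is equivariant. The localized mirror functor \cite{CHL} is an $\AI$-homomorphism
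\[\CF:\CA_T^{b^0}\to\End_S(E)^\Gamma,\qquad \CF_s(x_1,\dots,x_s)=m_{s+1}^{b^0,\dots,b^0,b(z)}(x_1,\dots,x_s,\,\cdot\,).\]
We need not keep track of the sign of $W_T$ or of passing to the opposite algebra, since $MF_G(W)^{op}\simeq MF_G(-W)\simeq MF_G(W)$.

Let $\mathcal O_1=S/(z-z^0(T))$ and $\mathcal O=\bigoplus_{\gamma\in\Gamma}\gamma_*\mathcal O_1$, with zero differential. We have $m_1^{b^0,b(z)}(1_\bL)=\pm(b(z)-b^0)$. So evaluation on $1_\bL$ is a closed map $E^\vee\to\mathcal O_1$. It induces a closed equivariant map $\epsilon:E^\vee\to\mathcal O$.

\emph{Step 2: for every graded finite rank factorization $P$ with the same potential as $E^\vee$, the map}
\[\epsilon_*:\Hom_S(P,E^\vee)\to\Hom_S(P,\mathcal O)\]
\emph{is a quasi-isomorphism.} Both sides are free over $\C[T]$ and bounded below in degree, so it suffices to prove this modulo $T$. Then $t=0$, $b^0=0$, and $E$ is the sum over $\chi$ of the modules $E_\chi$ with basis $\theta_I^\chi$. The translates of $1_\bL$ under $\Gamma$ form a basis of the span of the $\theta_\emptyset^\chi$. So $\epsilon$ becomes the sum of the augmentations $E_\chi^\vee\to\C$.

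Suppose that $z^\alpha\theta_{I'}$ occurs in the differential of $\theta_I$. Weight and degree give
\[\one_I+\alpha-\one_{I'}=q\one,\qquad |I'|=|I|+1-2q.\]
If $q<0$, the first equation forces $q=-1$, $I=\emptyset$ and $I'=[N]$, and the second gives $N=3$, which is excluded. If $q=0$ then $|\alpha|=1$, and these terms are exterior multiplication by $\sum z_i\theta_i$. The terms with $q>0$ lower $|I|$.

Grade the cone of $\epsilon_*$ by $|I|$, placing $\Hom(P,\C)$ in degree $-1$. This grading is finite. The part of the differential of degree $-1$ is the augmented Koszul complex of $(z_1,\dots,z_N)$ tensored with $P^\vee$, which is exact. All other parts have degree at least $0$. Hence the cone is acyclic.

\emph{Step 3: $\CF$ is a quasi-isomorphism.} Apply Step 2 with $P=E^\vee$ and take invariants. We get a quasi-isomorphism
\[\End_S(E)^\Gamma\to(E\otimes_S\mathcal O)^\Gamma=E\otimes_S\mathcal O_1=\CA_T^{b^0}.\]
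Its composite with $\CF_1$ is $x\mapsto m_2(x,1_\bL)=\pm x$. So $\CF_1$ is a quasi-isomorphism.

\emph{Step 4: identification of $E^\vee$.} Let $P_1$ be the Koszul factorization for the sequence $(z_i-z_i^0(T))$, and let $P=\bigoplus_\gamma\gamma_*P_1$. The augmentation $P\to\mathcal O$ has the property of Step 2, by the same proof. So it lifts to an equivariant map $P\to E^\vee$ which induces isomorphisms on cohomology of $\Hom(P,\cdot)$ and $\Hom(E^\vee,\cdot)$. This map is a homotopy equivalence.

Now set $T=1$. Morphisms between Koszul factorizations at different points are acyclic, and the endomorphisms of $P_1$ have cohomology supported at $z^0$. So completion at $z^0$ identifies $\End(P)^\Gamma$ with the endomorphisms of $\C^{st}\otimes\C[G]$ in $MF_G(\widehat W)$. We conclude by Theorem \ref{thm:mf}(a).
\end{proof}

\section{Kodaira-Spencer map}\label{sec:KS}
To use Proposition \ref{prop:gen}, we must check that $b^0$ is finite in the sense of Section \ref{sec:fuk}. As in \cite[Section 5]{Sh3}, the reason is that the $\theta_i$ have degree less than one and small action.

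\begin{lemma}\label{lem:fin}
If $\delta$, and then $\varepsilon$, are small enough, then $b(z^0)$ is finite for all $z^0$ and $t$.
\end{lemma}
\begin{proof}
Take all Floer Hamiltonians of size $O(\delta)$, and choose the data for the additional moduli spaces by the cut-off construction of Section \ref{sec:data}. Fix an operation and its inputs other than $b(z^0)$. Let $u$ be a rigid curve for this operation with $s$ further inputs $\theta_{i_1},\dots,\theta_{i_s}$. Below, $O(1)$ is independent of $s$, and the constant $C$ depends only on the data chosen in $\CP$.

Each further input adds one to the dimension of the space of domains, so $\ind D_u=-s+O(1)$. By monotonicity, the topological energy of $u$ minus $\frac12\ind D_u$ is a sum of contributions of its asymptotic chords, up to $O(1)$. By \eqref{eq:area} and \eqref{eq:ind}, an input $\theta_i$ contributes $\frac12\deg\theta_i=\frac12-p_i$, up to its action, which is $O(\delta)$. The curvature term is at most $O(\delta)s+O(1)$. So the geometric energy satisfies
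\[0\leq E(u)\leq O(1)-\sum_{j=1}^s(p_{i_j}-C\delta).\]
For $C\delta<\min p_i$, this bounds $s$.
\end{proof}

\begin{theorem}\label{thm:ks}
Suppose that Assumption \ref{as} holds. Let $z^0$ be an isolated critical point of $W_t$ with $W_t(z^0)=0$, with stabilizer $G$ and germ $\widehat W$. Then there is an idempotent $e\in QH^*(X,B)$ such that $D^\pi\CF(X,B)_e\simeq MF_G(\widehat W)$, and the composite
\[\ks:e\cdot QH^*(X,B)\xrightarrow{\ \CO\ }HH^*(\CA^{b^0})\cong HH^*(MF_G(\widehat W))\cong\Jac(\widehat W,G)\]
is an algebra isomorphism.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:pot}, $m(e^{b^0})=0$. By Lemma \ref{lem:fin}, $(\bL,b^0)$ is an object of $\CF(X,B)$. Its endomorphism algebra is smooth by Proposition \ref{prop:end} and Theorem \ref{thm:mf}(a). Now apply Proposition \ref{prop:gen} and Theorem \ref{thm:mf}(b).
\end{proof}

\begin{remark}
As in \cite{CL}, the map $\ks$ is a closed-open map followed by identifications coming from the localized mirror functor. The chain level definition in \cite{CL} uses Kuranishi structures, and we do not compare the two models.
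\end{remark}

\section{A Fano hypersurface for a given orbifold}\label{sec:real}
Let $G\subset SL_n(\C)$ be a finite diagonal group, and put $d=\max(\mu+1,n)$. We construct $Y$, $\CL$ and the $\sigma_i$ from $G$ and $d$. The mirror coordinates will be $z=(x,\zeta,y)$, where $x\in\C^n$ and $\zeta\in\C^2$. At the critical point that we use, $x$ vanishes and all coordinates of $\zeta$ and $y$ are non-zero.

\subsection{A toric variety with the required monomials}
Let
\[\Lambda_0=\{(a,c)\in\Z^n\times\Z^2: x^a\text{ is $G$-invariant and }|a|+|c|\equiv0\bmod n+2\}.\]
It contains $\one$ because $G\subset SL_n(\C)$. Its only vectors with entries in $\{0,1\}$ are $0$ and $\one$. Its projection to $\Z^n$ is the lattice of all invariant exponents.

We choose a finite set of primitive vectors of $\Lambda_0$, each non-negative and with a zero entry.
\begin{enumerate}[(a)]
\item For each invariant monomial $x^a$ with $0<|a|\leq d$, take $(a,c,0)$, $(a,c',0)$ and $(a,0,c)$, where $(|a|+c)/(n+2)$ and $(|a|+c')/(n+2)$ are distinct primes larger than $d$. The $1$-jets of $\zeta_1^c,\zeta_1^{c'},\zeta_2^c$ at $(1,1)$ form a basis of the space of $1$-jets.
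\item Take finitely many primitive vectors $(0,c)\geq0$ such that the points $c$ lie on no conic. Then the monomials $\zeta^c$ span the $2$-jets at $(1,1)$.
\end{enumerate}

Consider the fan of $\PP^{n+1}$ with the lattice $\Lambda_0/\Z\one$. By star subdivisions, we refine it to a smooth projective fan whose rays include the chosen vectors. Let $Y_0$ be its toric variety, with Cox coordinates $\xi_v$ and divisors $E_v$. Represent each ray by the vector $\bar a(v)\in\Lambda_0$ whose minimal entry is $0$. The monomials
\[\sigma_i=\prod_v\xi_v^{\bar a(v)_i},\qquad 1\leq i\leq n+2,\]
have the same class $\CL_0$. They have no common zero, since the fan refines that of $\PP^{n+1}$. So $\CL_0$ is nef.

Each $\bar a(v)$ has an entry at least $2$, and we choose $i(v)$ with $\bar a(v)_{i(v)}\geq2$. Put $A=\sum_v\bar a(v)_1$. The ray through $\one_1$ shows that $A\geq n+2$.

\subsection{Making the hypersurface Fano}
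Choose integers $r_v\geq2A+1$ such that $2\sum r_vE_v-K_{Y_0}-\CL_0$ is ample, and put $r=\sum r_v$. This is possible because some ample divisor has all coefficients positive. Consider the following coordinates, with classes in $\mathrm{Pic}(Y_0)\oplus\Z^2$:
\[
\begin{array}{c|ccccc}
\text{coordinate}&\xi_v&\xi^+_{v,k}&\xi^-_{v,k}&u_j^+&u_j^-\\ \hline
\text{class}&(E_v,0,0)&(E_v,-1,0)&(E_v,0,-1)&(0,1,0)&(0,0,1)
\end{array}
\]
Here $1\leq k\leq r_v$ and $0\leq j\leq r$. We call $\xi^\pm_{v,k}$ and $u_j^\pm$ the \emph{new} coordinates.

Let $Y$ be the GIT quotient for a character $(H,1,1)$ with $H$ ample on $Y_0$. A point is semistable exactly when $u^+\neq0$, $u^-\neq0$, and the rays $v$ for which $\xi_v$ and all $\xi^\pm_{v,k}$ vanish span a cone of the fan of $Y_0$. This locus does not depend on $H$, and the torus acts freely on it. So $Y$ is a smooth projective toric variety of dimension $n+1+4r$, on which all the classes $(H,1,1)$ are ample.

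Put $\CL=(\CL_0,0,0)$. It is generated by the monomials obtained from the $\sigma_i$ by replacing some of the $\xi_v$ by products $\xi^\pm_{v,k}u^\pm_j$, so it is nef. Moreover
\[-K_Y-\CL=\Big(2\sum r_vE_v-K_{Y_0}-\CL_0,\ 1,\ 1\Big)\]
is ample. Let $X\in|\CL|$ be a smooth member.

We need $N=n+2+4r$ monomials. We take $\sigma_1,\dots,\sigma_{n+2}$ and, for each sign,
\[\sigma^\pm_{v,k}=\sigma_{i(v)}\Big(\frac{\xi^\pm_{v,k}u_0^\pm}{\xi_v}\Big)^2,\qquad
\sigma^\pm_{(j)}=\prod_v\big(\xi^\pm_{v,k(j)}u^\pm_j\big)^{\bar a(v)_1}\quad(1\leq j\leq r),\]
where $k(j)=\min(j,2A+1)$. The mirror coordinates of the first $n+2$ monomials are $(x,\zeta)$. Those of the others are $y=(y^+,y^-)\in\C^{2r}\times\C^{2r}$.

\begin{lemma}\label{lem:as}
These monomials are affinely independent and satisfy Assumption \ref{as}. The stabilizer in $\Gamma$ of a point $(0,\zeta,y)$, with all coordinates of $\zeta$ and $y$ non-zero, is $G$, acting on $x$ in the given way.
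\end{lemma}
\begin{proof}
Write $[w]$ for the exponent of a Cox coordinate $w$, viewed as an affine function on $M$. The $4r$ functions $[\xi^\pm_{v,k}]$ and $[u^\pm_j]$, $j\geq1$, map $M$ onto $\Z^{4r}$. Their common zero set has dimension $n+1$, so it is the affine span of the independent points $\sigma_1,\dots,\sigma_{n+2}$. Hence an affine function vanishing at these points has the form
\[\varphi=\sum\alpha^\pm_{v,k}[\xi^\pm_{v,k}]+\sum_{j\geq1}\beta^\pm_j[u_j^\pm],\]
with integer coefficients if $\varphi$ is integral. We have $\varphi(\sigma^\pm_{v,k})=2\alpha^\pm_{v,k}$. If all these vanish, then $\varphi(\sigma^\pm_{(j)})=A\beta_j^\pm$. This proves affine independence. It also shows that $\varphi=0$ if $\varphi$ is integral with values in $\{0,1\}$ on our monomials.

The projection of $\Lambda$ to the first $n+2$ entries is generated by $\one$ and the $\bar a(v)$, so it equals $\Lambda_0$. Thus a vector of $\Lambda$ with entries in $\{0,1\}$ is constant on these entries. Subtracting it from $\one$ if necessary, we are in the case just treated. This proves (i).

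Let $p^0$ give weight $1/(2A+1)$ to each of $\sigma^+_{(1)},\dots,\sigma^+_{(2A+1)}$. No Cox coordinate occurs in two of these monomials, and all exponents are at most $A$. So $p^0\cdot a(w)\leq A/(2A+1)<\frac12$ for every $w$, and $p_i^0<\frac14$. A nearby rational vector with positive entries gives (ii).

Finally, an element $(g,1,1)$ of the diagonal torus lies in $\Gamma$ exactly when $g^a=1$ for all $a$ in the projection of $\Lambda$ to $\Z^n$. This projection is the lattice of $G$-invariant exponents, so the condition means $g\in G$.
\end{proof}

\subsection{Choosing the $B$-field}
Since the constants in Theorem \ref{thm:pot} are non-zero, we may give the monomials $z^{a(w)}$ of $W_t$ arbitrary non-zero coefficients by choosing $t$.

A new coordinate $w$ of sign $\pm$ contributes a monomial $(y^\pm)^{b_w}$ in $y^\pm$ alone. For a fixed sign there are $2r+1$ vectors $b_w\in\Z^{2r}$. They span $\Q^{2r}$ by the proof of Lemma \ref{lem:as}. They satisfy $\sum\lambda_wb_w=0$, where $\lambda_w=1$ for $w=u_j^\pm$ and $\lambda_w=-1$ for $w=\xi^\pm_{v,k}$. Note that $\sum\lambda_w=1$.

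\begin{lemma}\label{lem:circuit}
The polynomial $Q(y)=\sum_w\lambda_w(y^+)^{b_w}-\sum_w\lambda_w(y^-)^{b_w}$ has a non-degenerate critical point at $y=\one$, with critical value $0$.
\end{lemma}
\begin{proof}
The point is critical by the linear relation, and the value is $1-1=0$. In logarithmic coordinates, the Hessian of each sum is the restriction of the form $\sum\lambda_wX_w^2$ on $\C^{2r+1}$ to the hyperplane $\sum\lambda_wX_w=0$. This hyperplane is the orthogonal complement of $(1,\dots,1)$, which has square $1$. So the restriction is non-degenerate.
\end{proof}

For $\eta\neq0$ and $\tau=(\tau_v)$ with all $\tau_v\neq0$, we can therefore choose $t$ so that
\begin{equation}\label{eq:Wt}
W_t=\eta^{-1}Q(y)+\Psi_\tau,\qquad \Psi_\tau=c_0z^\one+\sum_v\tau_v\,(x,\zeta)^{\bar a(v)}\,y^{b(v)}.
\end{equation}
Here $v$ runs over the rays of $Y_0$, and $b(v)$ lists the exponents of $\xi_v$ in the last $4r$ monomials.

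\begin{prop}\label{prop:tune}
Let $W$ be $G$-invariant, with $W(0)=0$ and an isolated critical point of Milnor number at most $\mu$. There are $t$ and a critical point $z^0$ of $W_t$, with stabilizer $G$, at which $W_t$ is $G$-equivariantly formally equivalent to the sum of $W(x)$ and a non-degenerate quadratic form in $4r+2$ invariant variables.
\end{prop}
\begin{proof}
By finite determinacy we may assume that $W$ is a polynomial of degree at most $d$. For the moment, allow $\tau_v=0$. By the choices (a) and (b), there is $\tau^0$ such that
\[\Psi_{\tau^0}(x,\zeta,\one)-W(x)\in(\zeta_1-1,\zeta_2-1)^2,\]
and such that the Hessian in $\zeta$ at $x=0$, $\zeta=(1,1)$ is non-degenerate. Here the term $c_0x_1\cdots x_n\zeta_1\zeta_2$ is cancelled to first order in $\zeta$ by the monomials (a) with $a=(1,\dots,1)$, which are available since $d\geq n$.

For $\eta\neq0$, the critical point equations of \eqref{eq:Wt} in the variables $(\zeta,y)$ are
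\[\partial_\zeta\Psi_\tau=0,\qquad \partial_yQ+\eta\,\partial_y\Psi_\tau=0.\]
They make sense at $\eta=0$. At $(x,\tau,\eta)=(0,\tau^0,0)$ they have the solution $\zeta=(1,1)$, $y=\one$. Their Jacobian there is block triangular, with the two non-degenerate Hessians on the diagonal. So they have a unique nearby solution, which is holomorphic in $(x,\tau,\eta)$ and $G$-invariant in $x$.

Let $W^{\rm eff}(x;\tau,\eta)$ be the value of \eqref{eq:Wt} at this solution. Since $y-\one=O(\eta)$, Lemma \ref{lem:circuit} gives $\eta^{-1}Q(y)=O(\eta)$. So $W^{\rm eff}$ extends holomorphically to $\eta=0$, where it is the critical value in $\zeta$ of $\Psi_\tau(x,\zeta,\one)$. For $\tau=\tau^0$ the critical point is $\zeta=(1,1)$ for all small $x$. Hence
\[W^{\rm eff}(x;\tau^0,0)=W(x),\qquad \frac{\partial W^{\rm eff}}{\partial\tau_v}(x;\tau^0,0)=x^{a},\quad\text{where }\bar a(v)=(a,c).\]

Every invariant monomial of degree at most $d$, including $1$, occurs as such an $x^a$ for at least two rays. This has two consequences. First, the map
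\[\tau\longmapsto W^{\rm eff}(\,\cdot\,;\tau,\eta)\in\big(\C[[x]]/\fm^{d+1}\big)^G\]
is a submersion near $\tau^0$ for small $\eta$, and its fibre over $W$ is a non-empty manifold. Second, no $d\tau_v$ vanishes on the kernel of its differential at $(\tau^0,0)$, and by continuity the same holds nearby. So for small $\eta\neq0$ the fibre contains a point with all $\tau_v\neq0$. This determines $t$.

Let $z^0$ be the solution over $x=0$. All coordinates of $\zeta$ and $y$ at $z^0$ are close to $1$, so the stabilizer is $G$ by Lemma \ref{lem:as}. The Hessian of $W_t$ in $(\zeta,y)$ is non-degenerate at $z^0$. By the Morse lemma with parameters $x$, whose coordinate change can be taken $G$-invariant in $x$, the germ of $W_t$ is $W^{\rm eff}(x)$ plus a non-degenerate quadratic form. Finally $W^{\rm eff}\equiv W$ modulo $\fm^{d+1}$, and finite determinacy applies.
\end{proof}

\begin{theorem}\label{thm:main}
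The Fano variety $X$ has the property stated in Theorem \ref{thm:1}.
\end{theorem}
\begin{proof}
The construction of $X$ used only $G$ and $\mu$. Given $W$, choose $t$ and $z^0$ by Proposition \ref{prop:tune}. Then $z^0$ is an isolated critical point with critical value $0$. By Lemma \ref{lem:as}, Theorem \ref{thm:ks} applies. By Theorem \ref{thm:mf}(c), the resulting summand is $MF_G(W)$, and by Theorem \ref{thm:mf}(b) its Hochschild cohomology is $\Jac(W,G)$.
\end{proof}

\begin{remark}
The $B$-field cannot be omitted. There are only countably many deformation types of Fano varieties, while the Jacobian algebras of smooth plane cubics already form uncountably many isomorphism classes. Some condition on the determinant is also necessary, since Fukaya categories are weakly Calabi-Yau and the Serre functor of $MF_G(W)$ is a shift of the twist by the determinant character. Our method does not cover non-abelian $G$.
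\end{remark}

\section{Calabi-Yau hypersurfaces and cubic fourfolds}\label{sec:cy}
For a $\Z$-graded dg category $\mathcal C$, let $\mathcal C_{\Z/2}$ be the split closure of the $\Z/2$-graded category obtained by reducing the grading modulo $2$.

\begin{corollary}\label{cor:cy}
\begin{enumerate}[(1)]
\item For each $n\geq3$ there is a smooth Fano variety $X$ with the following property. For every smooth hypersurface $V\subset\C\PP^{n-1}$ of degree $n$, there are $B$ and $e$ such that
\[D^\pi\CF(X,B)_e\simeq D^b\mathrm{Coh}(V)_{\Z/2},\qquad e\cdot QH^*(X,B)\cong H^*(V,\wedge^*T_V).\]
\item There is a smooth Fano variety $X$ such that, for every smooth cubic fourfold $V$ with Kuznetsov component $\mathrm{Ku}(V)$, the category $\mathrm{Ku}(V)_{\Z/2}$ is a summand of $D^\pi\CF(X,B)$ for some $B$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $W$ be the equation of $V$, of degree $d$ in $n$ variables, and let $G=\Z/d$ act by scalars. In both cases $d$ divides $n$, so $G\subset SL_n(\C)$. The Milnor number $(d-1)^n$ does not depend on $V$. So Theorem \ref{thm:main} provides one $X$ for all $V$.

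By Orlov's theorem \cite{Or}, in its dg form \cite{CT}, the category of graded matrix factorizations of $W$ is $D^b\mathrm{Coh}(V)$ in case (1) and $\mathrm{Ku}(V)$ in case (2). In this category the grading shift by $d$ is the shift $[2]$. Reducing the grading of modules modulo $d$ therefore embeds its $\Z/2$-graded version fully faithfully in $MF_G(W)$. The image contains all twists of $\C^{st}$, so it split-generates by Theorem \ref{thm:mf}(a). This gives the statements about categories. The ring isomorphism in (1) follows from $HH^*(V)\cong H^*(V,\wedge^*T_V)$ \cite{CV}.
\end{proof}

For $n=5$ the factor $e\cdot QH^*(X,B)$ has dimension $208$. Its even part has dimension $204$ and carries the Yukawa coupling of the given quintic. Its odd part has dimension $4$ and consists of the twisted sectors of $\Z/5$. Thus the Yukawa coupling of every smooth quintic threefold is determined by the three-point genus zero Gromov-Witten invariants of one Fano variety, together with a choice of $B$ and $e$.

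\end{document}
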